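# The random-to-random shuffle with arbitrary card weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dieker and Saliola diagonalized the shuffle that removes a uniformly random card and reinserts it at random. We extend their theorem to arbitrary card weights and to the removal of any number of cards. The weighted shuffles commute, and their eigenvalues are read off from the solutions of one Wronskian equation. For generic weights, an explicit lift of kernel vectors gives an eigenbasis of the one-card shuffle. We also prove that, for every distribution of the removed set, the second eigenvalue is attained on inversion indicators. If card $a$ is chosen with probability $p_a$, the spectral gap is exactly $(1+1/n)(y_1+y_2)$, where $y_1,y_2$ are the two smallest critical points of $y\prod_a(y-p_a)$.

## 1. Introduction

Let $n\ge2$, and let $F$ be the space of complex functions on the orderings of the cards $[n]=\{1,\dots,n\}$. The symmetric group $\mathfrak S_n$ acts on $F$ by relabelling cards.

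For $A\subseteq[n]$, let $E_A$ be the transition operator that removes the cards in $A$ and reinserts them uniformly at random. It is the orthogonal projection onto the functions of the relative order of $[n]\setminus A$. Write $E_a=E_{\{a\}}$. For weights $p_1,\dots,p_n>0$, put

$$R_k(p)=\sum_{|A|=k}p^AE_A,\qquad p^A=\prod_{a\in A}p_a .$$

Dividing by the elementary symmetric polynomial $e_k(p)$ gives a symmetric Markov matrix. If $\sum p_a=1$, then $R_1(p)$ chooses card $a$ with probability $p_a$ and reinserts it at random.

We write $S^\mu$ for a Specht module and $s_\mu$ for a Schur function. The number of standard tableaux of shape $\mu$ whose first ascent is even (desarrangement tableaux) is $d^\mu$. The sum of the contents of the cells of $\lambda/\mu$ is $\operatorname{diag}(\lambda/\mu)$.

### Previous results

Let $\mathbf 1=(1,\dots,1)$.

- Dieker and Saliola [DS] proved that the eigenvalues of $nR_1(\mathbf 1)$ are indexed by horizontal strips $\lambda/\mu$ with $|\lambda|=n$. They equal
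$$\binom{n+1}2-\binom{|\mu|+1}2+\operatorname{diag}(\lambda/\mu),\tag{1}$$
with multiplicity $d^\mu\dim S^\lambda$. They also treated repeated cards and built eigenbases by lifting kernel vectors.
- Reiner, Saliola and Welker [RSW] proved that the $R_k(\mathbf 1)$ commute. Lafrenière [L] computed their eigenvalues.
- Axelrod-Freed, Brauner, Chiang, Commins and Lang [ABCCL] extended (1) to the Hecke algebra. Brauner, Commins, Grinberg and Saliola [BCGS] did so for all $k$, found closed formulas, and determined the second eigenvalue.
- In another direction, Wang [W] bounded the gap and the mixing time for linear extensions of a poset.

The exact spectra above concern elements of a group algebra or Hecke algebra acting on positions. For unequal weights, $R_k(p)$ is in general not such an element, so the Fourier reduction of those papers is unavailable. The spectrum with arbitrary weights is classical for random-to-*top*, the Tsetlin library [P, BHR]. I know of no earlier determination of the spectrum or the gap for weighted random-to-random.

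### New results

Let $V\subset\mathbb C[u]$ have dimension $d$. The orders of vanishing of its nonzero elements at a point are $\lambda_i+d-i$ $(1\le i\le d)$ for a partition $\lambda$, called the *ramification* of $V$ there. The Wronskian of $V$ vanishes to order $|\lambda|$ at that point.

Let $\mu=(\mu_1,\dots,\mu_m)$ be a partition of $m\le n$, padded with zeros, and put $h=n-m$. Let $\mathcal V_\mu(p)$ be the set of spaces

$$V=\operatorname{span}\{G,\ u^{h+1}w_1,\dots,u^{h+1}w_m\}$$

such that $G=1+g_1u+\dots+g_hu^h$ has degree $h$, each $w_i$ is a polynomial of degree $\mu_i+m-i$, and

$$\operatorname{Wr}(G,u^{h+1}w_1,\dots,u^{h+1}w_m)=\text{const}\cdot u^{hm}\prod_{a=1}^n(1+p_au).\tag{2}$$

The space $V$ determines $G$. Set $g_0=1$, and $g_k=0$ for $k>h$.

Let $C_1,\dots,C_l$ be the classes of cards of equal weight, and put $\Gamma=\prod_i\mathfrak S_{C_i}$. Let $\lambda^i(V)$ be the ramification of $V$ at $-1/p_a$, where $a\in C_i$.

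**Theorem 1 (spectrum).** *For all positive weights, $R_0(p),\dots,R_n(p)$ commute. There is a decomposition of $\Gamma$-modules*

$$F=\bigoplus_{|\mu|\le n}\ \bigoplus_{V\in\mathcal V_\mu(p)}F_V,\qquad F_V\cong\big(S^{\lambda^1(V)}\boxtimes\dots\boxtimes S^{\lambda^l(V)}\big)^{\oplus d^\mu},$$

*in which $R_k(p)$ acts on $F_V$ as the scalar*

$$r_k=g_k\binom{n-|\mu|}{k}\Big/\binom nk .\tag{3}$$

*The number of $V\in\mathcal V_\mu(p)$ with given $\lambda^1,\dots,\lambda^l$ is $\langle s_\mu s_{(h)},\,s_{\lambda^1}\cdots s_{\lambda^l}\rangle$.*

For distinct weights there are thus $\binom nm\dim S^\mu$ solutions, each contributing multiplicity $d^\mu$. For equal weights, Pieri's rule gives one solution for each horizontal strip $\lambda/\mu$. Formula (1) is recovered at the end of Section 3.

Decks with identical cards of equal weight are covered by taking invariants under a Young subgroup of $\Gamma$. Independent removal of each card $a$ with probability $p_a/(1+p_a)$ is also covered, since its operator is a multiple of $\sum_kR_k(p)$.

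For the eigenvectors, let $K_m$ be the kernel of the ordinary random-to-random operator on orderings of $[m]$. For $f\in K_m$ and an injection $s:[m]\to[n]$, let $[s,f]\in F$ be $f$ evaluated on the relative order of the cards $s(1),\dots,s(m)$.

**Theorem 2 (eigenvectors).**

*(a) Let $\xi_1,\dots,\xi_m\in\mathbb C\setminus\{0,p_1,\dots,p_n\}$ be distinct. Suppose that $f\in K_m$ satisfies*

$$\sum_{j\ne i}\frac{\xi_j}{\xi_i-\xi_j}\big(1+(i\,j)\big)f=\Big(n+1+\sum_{a=1}^n\frac{p_a}{\xi_i-p_a}\Big)f\qquad(1\le i\le m).\tag{4}$$

*Then the vector*

$$\Psi=\sum_{s:[m]\hookrightarrow[n]}\ \prod_{i=1}^m\frac{\xi_i}{\xi_i-p_{s(i)}}\ [s,f]$$

*satisfies $R_1(p)\Psi=\big(\sum_ap_a-(1+\frac1n)\sum_i\xi_i\big)\Psi$.*

*(b) For all $p$ outside an algebraic hypersurface, $F$ has a basis of such vectors.*

Finally, let $x_{ab}\in F$ equal $1$ if $a$ precedes $b$ and $-1$ if $b$ precedes $a$. Put $x_{aa}=0$. Let $F_2$ be the span of the $x_{ab}$, which has dimension $\binom n2$.

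**Theorem 3 (second eigenvalue).**

*(a) For arbitrary $\alpha_A\ge0$, the operator $\sum_{A\subseteq[n]}\alpha_AE_A$ preserves $F_2$. Its second largest eigenvalue on $F$, counted with multiplicity, equals its largest eigenvalue on $F_2$.*

*(b) Let $y_1\le\dots\le y_n$ be the critical points of $y\prod_a(y-p_a)$, with multiplicity. The second largest eigenvalue of $R_k(p)$ is*

$$\frac{n+1}{n+1-k}\,e_k(y_3,\dots,y_n).$$

*In particular, if $\sum p_a=1$, the spectral gap of $R_1(p)$ is $(1+\frac1n)(y_1+y_2)$.*

Part (a) is an analogue, for arbitrary blocks of cards, of Aldous' spectral gap theorem for the interchange process [CLR]. At $p=\mathbf 1$ we have $y_1=1/(n+1)$ and $y_2=\dots=y_n=1$. Part (b) then gives the gap $(n+2)/n^2$ of [DS] and the $q=1$ second eigenvalue of [BCGS]. The Hecke deformation is not treated here.

### Results used

Besides standard representation theory of $\mathfrak S_n$, we use two theorems on Wronskians, stated in Section 4, and the following fact ([RW, Proposition 2.3]; see [DS, §4.4]).

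**(K)** Under relabelling, $K_m\cong\bigoplus_{\mu\vdash m}(S^\mu)^{\oplus d^\mu}$. Its dimension is the number of derangements of $[m]$.

## 2. Insertion and deletion

The relations (5) below are those of [DS, §5.3]. For Theorem 3 we need them on a larger state space, with the insertion rule of the Chinese restaurant process.

Fix $r\ge0$. A *seating* of a finite set $T$ distributes $T$ among one linearly ordered line, possibly empty, and $r$ labelled, nonempty, cyclically ordered tables. Let $\mathcal H_r(T)$ have the seatings as an orthonormal basis. Thus $\mathcal H_0([n])=F$.

For $a\notin T$, define $\mathrm{sh}_a:\mathcal H_r(T)\to\mathcal H_r(T\cup a)$ as the sum over the $|T|+1$ ways to insert $a$, either at the front of the line or directly after an element of $T$. Its adjoint $\partial_a$ deletes $a$, and gives $0$ if $a$ is alone at a table. On $\mathcal H_r(T)$, for $a\in T$ and distinct $b,c\notin T$,

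$$\mathrm{sh}_b\mathrm{sh}_c=\mathrm{sh}_c\mathrm{sh}_b,\qquad \partial_c\mathrm{sh}_c=|T|+1,\qquad \partial_a\mathrm{sh}_c=\mathrm{sh}_c\partial_a+(a\,c).\tag{5}$$

Here $(a\,c)$ relabels $a$ as $c$.

The first identity is adjoint to the fact that deletions commute, and the second is immediate. For the third, suppose first that $a$ is not alone at a table. Deleting $a$ merges the two insertion slots next to it, so the seating with $c$ in place of $a$ is counted one extra time. If $a$ is alone at a table, only the insertion of $c$ after $a$ survives, and both sides equal the relabelling.

Write $\mathrm{sh}_A=\prod_{a\in A}\mathrm{sh}_a$ and $\partial_A=\prod_{a\in A}\partial_a$. For $A\subseteq T$, (5) shows that

$$E_A^T=\frac{|T\setminus A|!}{|T|!}\,\mathrm{sh}_A\partial_A$$

is the orthogonal projection of $\mathcal H_r(T)$ onto $\mathrm{sh}_A\mathcal H_r(T\setminus A)$. We omit $T$ when $T=[n]$. For $r=0$ this is the earlier $E_A$.

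Call $f\in\mathcal H_r(S)$ *harmonic* if $\partial_af=0$ for all $a\in S$. The random-to-random operator is a multiple of $\sum_a\partial_a^*\partial_a$, so $K_m$ is the space of harmonic vectors in $\mathcal H_0([m])$. For harmonic $f\in\mathcal H_r([m])$ and an injection $s:[m]\to[n]$, put

$$[s,f]=\mathrm{sh}_{[n]\setminus\operatorname{im}s}(sf),$$

where $sf$ is $f$ relabelled by $s$. For $r=0$ this agrees with Section 1.

**Lemma 4.** *Let $B=[n]\setminus A$ and $j=|A\cap\operatorname{im}s|$. For every $r$,*

$$E_A[s,f]=\frac{|B|!}{(|B|+j)!}\sum_{s'}[s',f],\tag{6}$$

*where $s'$ runs over the injections $[m]\to B$ with $s'(i)=s(i)$ whenever $s(i)\in B$.*

*Proof.* Let $g$ be harmonic on $S$, and let $C$ be disjoint from $S$. By (5) and induction on $|C|$,

$$\partial_a\mathrm{sh}_Cg=\begin{cases}(|S|+|C|)\,\mathrm{sh}_{C\setminus a}\,g,&a\in C,\\[2pt] \sum_{c\in C}\mathrm{sh}_{C\setminus c}\,(a\,c)g,&a\in S.\end{cases}$$

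Each $(a\,c)g$ is again harmonic.

Apply $\partial_A$ to $[s,f]$. Deleting $A\setminus\operatorname{im}s$ first gives $\frac{n!}{(|B|+j)!}\mathrm{sh}_{B\setminus\operatorname{im}s}(sf)$. Deleting the remaining $j$ cards gives $\frac{n!}{(|B|+j)!}\sum_{s'}\mathrm{sh}_{B\setminus\operatorname{im}s'}(s'f)$. Now apply $\frac{|B|!}{n!}\mathrm{sh}_A$. ∎

In particular,

$$E_a[s,f]=\begin{cases}[s,f],&a\notin\operatorname{im}s,\\[2pt] \frac1n\sum_{c\notin\operatorname{im}s}[(a\,c)s,f],&a\in\operatorname{im}s.\end{cases}\tag{7}$$

For $\mu\vdash m$, let

$$M_\mu=\operatorname{Ind}_{\mathfrak S_m\times\mathfrak S_{n-m}}^{\mathfrak S_n}(S^\mu\boxtimes\mathrm{triv}).$$

It is spanned by formal symbols $[s,f]$, linear in $f\in S^\mu$, subject to $[s\tau,f]=[s,\tau f]$ for $\tau\in\mathfrak S_m$. The action is $\sigma[s,f]=[\sigma s,f]$. Define $E_A$ on $M_\mu$ by (6).

By Lemma 4, every copy of $S^\mu$ consisting of harmonic vectors in $\mathcal H_r([m])$ gives a map

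$$M_\mu\longrightarrow\mathcal H_r([n])\tag{8}$$

that commutes with $\mathfrak S_n$ and with all $E_A$. This map is nonzero because insertions are injective.

**Lemma 5.** *For $r=0$, the maps (8) give an isomorphism $\bigoplus_{|\mu|\le n}M_\mu^{\oplus d^\mu}\cong F$.*

*Proof.* Decompose each $K_m$ by (K). The orthogonal complement of the harmonic vectors in $\mathcal H_0(T)$ is $\sum_{a\in T}\mathrm{sh}_a\mathcal H_0(T\setminus a)$. By induction on $|T|$, the vectors $[s,f]$ span $F$. By (K), the source has dimension $\sum_m\binom nm\dim K_m=n!$. ∎

The underlying decomposition by subsets also appears in [CJS]; compare [RSW]. The summand $M_\emptyset$ consists of the constants. There is no summand with $m=1$, and the only one with $m=2$ is $M_{(1,1)}=F_2$.

For $a\ne b$, formula (6) gives the matrix needed in Theorem 3(a):

$$E_Ax_{ab}=\begin{cases}x_{ab},&a,b\notin A,\\ \frac1{n-|A|+1}\sum_{c\notin A}x_{cb},&a\in A,\ b\notin A,\\ 0,&a,b\in A.\end{cases}$$

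## 3. The shuffles as isotypic projections

We now realize all the $E_A$ on $M_\mu$ as isotypic projections in a larger symmetric group. The device of adjoining a rectangle is familiar from Hecke algebras of type B [O].

Fix $\mu\vdash m$ and $h=n-m$. Put

$$\kappa=(h^m),\qquad\Lambda=(h+\mu_1,\dots,h+\mu_m,h).$$

The skew shape $\Lambda/\kappa$ has $n$ cells. It consists of a copy of $\mu$, whose first cell has content $h$, and a *bottom row* of length $h$, whose first cell has content $-m$. The two pieces share no row or column.

Let $Z$ be a set of $hm$ new letters. Regard $S^\Lambda$ as a unitary representation of $\mathfrak S_{Z\sqcup[n]}$, and set

$$Y=\operatorname{Hom}_{\mathfrak S_Z}(S^\kappa,S^\Lambda),\qquad X_a=\sum_{z\in Z}(z\,a),\qquad L_a=X_a+\sum_{1\le b<a}(b\,a).$$

The group $\mathfrak S_n$ and the elements $X_a$ commute with $\mathfrak S_Z$, so they act on $Y$.

By Young's orthogonal form (see [OV]), $Y$ has an orthonormal basis $v_t$ indexed by the standard tableaux $t$ of shape $\Lambda/\kappa$. If $c_t(a)$ is the content of the cell containing $a$, then

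$$L_av_t=c_t(a)v_t,\qquad (i\ \,i{+}1)v_t=\delta^{-1}v_t+\sqrt{1-\delta^{-2}}\;v_{t'}.\tag{9}$$

Here $\delta=c_t(i+1)-c_t(i)$, and $t'$ is $t$ with $i$ and $i+1$ exchanged. The last coefficient is nonzero exactly when $t'$ is standard. The contents $c_t(1),\dots,c_t(n)$ determine $t$. Hence a subspace invariant under all $L_a$ is spanned by some of the $v_t$.

Define $\Pi_a=(h-X_a)/n$ on $Y$. Since $X_1=L_1$, the operator $\Pi_1$ projects onto the span of the $v_t$ with $1$ in the bottom row. By conjugation, every $\Pi_a$ is an orthogonal projection. Let $\Pi_A$ be the orthogonal projection onto $\bigcap_{a\in A}\operatorname{im}\Pi_a$.

**Proposition 6.**

1. *$Y$ is irreducible under $\mathfrak S_n$ together with the $\Pi_a$.*
2. *If $|A|=k\le h$, then $\Pi_A$ is induced by the isotypic projection of $\mathfrak S_{Z\cup A}$ of type $(h^m,k)$. If $|A|>h$, then $\Pi_A=0$.*
3. *There is an $\mathfrak S_n$-isomorphism $M_\mu\to Y$ carrying each $E_a$ to $\Pi_a$. If $d^\mu>0$, it carries each $E_A$ to $\Pi_A$.*

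*Proof.* 1. A nonzero invariant subspace is invariant under the $L_a$, so it contains some $v_t$. Any two standard tableaux of a skew shape are connected by exchanges of consecutive entries through standard tableaux. By (9), the subspace contains every $v_t$.

2. By conjugation we may take $A=[k]$. Let $Y'$ be the span of the $v_t$ with $1,\dots,k$ in the bottom row. This is the image of the stated isotypic projection if $k\le h$, and it is zero otherwise. It is $\mathfrak S_k$-invariant and lies in $\operatorname{im}\Pi_1$. Hence it lies in $I=\operatorname{im}\Pi_{[k]}$.

Conversely, $I$ is $\mathfrak S_k$-invariant, and $X_1,\dots,X_k$ act on it as the scalar $-m$. So $L_1,\dots,L_k$ preserve $I$. The remaining $L_b$ commute with $X_1,\dots,X_k$, so they also preserve $I$. Thus $I$ is spanned by basis vectors.

Suppose that $v_t\in I$ has an entry $j\le k$ outside the bottom row, and take $j$ minimal. Exchange $j$ with $j-1$, then $j-1$ with $j-2$, and so on. All resulting tableaux are standard. By (9), $I$ contains a basis vector with $1$ outside the bottom row. This contradicts $I\subseteq\operatorname{im}\Pi_1$. So $I=Y'$.

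3. Let $|S|=m$ and $U=\operatorname{im}\Pi_{[n]\setminus S}$. We claim that $U\cong S^\mu\boxtimes\mathrm{triv}$ under $\mathfrak S_S\times\mathfrak S_{[n]\setminus S}$, and that on $U$,

$$n\Pi_a=\sum_{c\in[n]\setminus S}(a\,c)\qquad(a\in S).\tag{10}$$

By conjugation it suffices to take $[n]\setminus S=[h]$ and $a=h+1$. By part 2, $U$ is spanned by the $v_t$ whose bottom row is $1,\dots,h$. The first claim therefore follows from (9). In these tableaux $h+1$ occupies the first cell of $\mu$. So $L_{h+1}=h$ on $U$, which is (10).

Now take $S=[m]$ and identify $S^\mu$ with $U$. Send $[s,f]$ to $\sigma f$, where $\sigma\in\mathfrak S_n$ extends $s$. This map is well defined, nonzero and $\mathfrak S_n$-equivariant. By (7) and (10), it carries $E_a$ to $\Pi_a$. It is onto by part 1. Both spaces have dimension $\binom nm\dim S^\mu$, so it is an isomorphism.

Finally, a function in $F$ fixed by every $E_a$, $a\in A$, depends only on the order of $[n]\setminus A$: move the cards of $A$ to the front one at a time. So $E_A$ is the spectral projection of $\sum_{a\in A}E_a$ for the eigenvalue $|A|$, on $F$ and on each of its summands $M_\mu$. The same description holds for $\Pi_A$ in terms of the $\Pi_a$. This proves the last assertion. ∎

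**Equal weights.** By Pieri's rule, $Y\cong M_\mu$ contains $S^\lambda$ once for each horizontal strip $\lambda/\mu$, and nothing else. The element $\sum_aL_a$ acts as $\operatorname{diag}(\Lambda/\kappa)=\operatorname{diag}(\mu)+\binom h2$. The sum of the transpositions of $\mathfrak S_n$ acts on $S^\lambda$ as $\operatorname{diag}(\lambda)$. Hence $nR_1(\mathbf 1)=nh-\sum_aX_a$ acts there as

$$nh-\binom h2+\operatorname{diag}(\lambda/\mu),$$

which is (1).

## 4. Proof of Theorem 1

Let $V\subset\mathbb C[u]$ have basis $f_1,\dots,f_d$. For a partition $\lambda$ with at most $d$ parts, put

$$\Delta^\lambda(V;x)=\det\big(f_i^{(\lambda_j+d-j)}(x)\big)_{i,j=1}^d,$$

and put $\Delta^\lambda=0$ for longer partitions. If $V$ has ramification $\rho$ at $x$, then row reduction shows that $\Delta^\rho(V;x)\ne0$, and that $\Delta^\lambda(V;x)=0$ unless $\lambda\supseteq\rho$.

For $\Lambda\vdash N$ with at most $d$ parts, let $\mathcal X^\Lambda$ be the set of spaces having a basis of degrees $\Lambda_i+d-i$, $1\le i\le d$. We use the following two results.

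**(KP)** (Karp–Purbhoo [KP, Theorems 1.1 and 1.3].) For $z_1,\dots,z_N\in\mathbb C$, the elements

$$\beta^\lambda(x)=\sum_{\substack{X\subseteq[N]\\|X|=|\lambda|}}\ \sum_{\sigma\in\mathfrak S_X}\chi^\lambda(\sigma)\,\sigma\prod_{i\notin X}(z_i+x)$$

commute for all $\lambda$ and $x$. Their joint eigenspaces $\mathcal E_V\subseteq S^\Lambda$ correspond bijectively to the $V\in\mathcal X^\Lambda$ whose Wronskian is proportional to $\prod_i(u+z_i)$. For a suitable basis of $V$, each $\beta^\lambda(x)$ acts on $\mathcal E_V$ as $\Delta^\lambda(V;x)$.

The last statement at $x=0$ is their Theorem 1.3(v). The general case follows from their translation identity 1.3(ii), which matches Taylor's formula for $\Delta^\lambda(V;x)$.

**(MTV)** (Mukhin–Tarasov–Varchenko [MTV], transversality for real points.) Let $x_1,\dots,x_s$ be distinct real numbers, and let $\rho^1,\dots,\rho^s$ be partitions of total size $N$. The number of $V\in\mathcal X^\Lambda$ with ramification $\rho^i$ at $x_i$ for every $i$ is exactly $\langle s_\Lambda,s_{\rho^1}\cdots s_{\rho^s}\rangle$.

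Fix $\mu$. Apply these results with $d=m+1$, the shape $\Lambda$ of Section 3, and index set $Z\sqcup[n]$. Take $z_i=0$ for $i\in Z$ and $z_a=1/p_a$ for $a\in[n]$. The prescribed Wronskian is then the right side of (2).

**Step 1: the eigenspaces are irreducible.** For real $x$, the $\beta^\lambda(x)$ are self-adjoint, so $S^\Lambda=\bigoplus_V\mathcal E_V$. They commute with $\mathfrak S_Z\times\Gamma$, so each $\mathcal E_V$ is a module for this group.

Let $C$ be a nonempty set among $Z,C_1,\dots,C_l$, with common parameter $z$. For $\lambda\vdash|C|$, only $X=C$ contributes to $\beta^\lambda(-z)$. So $\beta^\lambda(-z)$ is a nonzero multiple of the $\lambda$-isotypic projection of $\mathfrak S_C$.

Among partitions of $|C|$, only the ramification of $V$ at $-z$ has $\Delta^\lambda(V;-z)\ne0$. Hence $\mathcal E_V$ is isotypic for $\mathfrak S_Z\times\Gamma$, and its type is the list of ramifications of $V$. By (MTV), the number of $V$ of a given type equals the multiplicity of that type in $S^\Lambda$. Therefore every $\mathcal E_V$ is irreducible.

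It follows that $Y=\bigoplus Y_V$, summed over the $V$ with ramification $\kappa$ at $0$, where

$$Y_V=\operatorname{Hom}_{\mathfrak S_Z}(S^\kappa,\mathcal E_V)\cong S^{\lambda^1(V)}\boxtimes\dots\boxtimes S^{\lambda^l(V)}.$$

**Step 2: these spaces $V$ form $\mathcal V_\mu(p)$.** The degrees occurring in $V$ are $h$ and $h+1+\mu_i+m-i$. Ramification $\kappa$ at $0$ means that the vanishing orders there are $0,h+1,\dots,h+m$.

In that case the elements of $V$ vanishing at $0$ form an $m$-dimensional space of multiples of $u^{h+1}$. An element of degree $h$ cannot lie in this space. So $V$ has the form in Section 1.

Conversely, a space in $\mathcal V_\mu(p)$ has ramification containing $\kappa$ at $0$. By (2) this ramification has size $hm$, so it equals $\kappa$.

**Step 3: the eigenvalues.** Let $k\le h$, and let $\eta_k$ be the product of the hook lengths of $(h^m,k)$. Only sets $X\supseteq Z$ contribute to $\beta^{(h^m,k)}(0)$. By Proposition 6(2), on $Y$ we have

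$$\beta^{(h^m,k)}(0)=\frac{\eta_k}{p_1\cdots p_n}\sum_{|A|=k}p^A\Pi_A .\tag{11}$$

The determinant $\Delta^{(h^m,k)}(V;0)$ uses derivatives of orders $h+m,\dots,h+1$ and $k$. The $k$th derivative of each $u^{h+1}w_i$ vanishes at $0$. Therefore

$$\Delta^{(h^m,k)}(V;0)\big/\Delta^{(h^m)}(V;0)=G^{(k)}(0)=k!\,g_k.$$

Adding a row of length $k$ to the rectangle increases every hook in its first $k$ columns by one. So

$$\frac{\eta_k}{\eta_0}=k!\prod_{j=1}^k\frac{n+1-j}{h+1-j}=k!\binom nk\Big/\binom hk .$$

Dividing (11) by its case $k=0$ shows that $\sum_{|A|=k}p^A\Pi_A$ acts on $Y_V$ as the scalar (3). For $k>h$ it acts as $0$, by Proposition 6(2).

Lemma 5 and Proposition 6(3) transfer this decomposition to $F$. The $R_k(p)$ are simultaneously diagonal, so they commute. The count of solutions follows by restricting $Y\cong M_\mu$ to $\Gamma$. ∎

Identity (11) exhibits the $R_k(p)$ as images of elements of the commutative Gaudin algebra generated by the $\beta^\lambda$. This explains their commutativity without a recursion on shuffles. For $p=\mathbf 1$, finding such an explanation is recorded in [BCGS] as a problem of Reiner.

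## 5. Proof of Theorem 2

The vector $\Psi$ is a Bethe ansatz of Gaudin type [G]. The proof of completeness follows the asymptotic method of Reshetikhin and Varchenko [RV].

**(a)** Put $\phi_i(a)=\xi_i/(\xi_i-p_a)$. Direct calculation gives

$$p_a\phi_i(a)=\xi_i(\phi_i(a)-1),\qquad p_a\phi_i(a)\phi_j(a)=\frac{\xi_i\xi_j}{\xi_i-\xi_j}\big(\phi_j(a)-\phi_i(a)\big).\tag{12}$$

Write $s_i=s(i)$, and set

$$Q(s)=\prod_l\phi_l(s_l),\qquad Q_i(s)=\prod_{l\ne i}\phi_l(s_l),\qquad \Psi_i(g)=\sum_sQ_i(s)[s,g].$$

Let $D=n\sum_ap_a(1-E_a)$. By (7), $D\Psi=\sum_s\omega(s)[s,f]$, where

$$\begin{aligned}\omega(s)&=\sum_iQ_i(s)\Big(np_{s_i}\phi_i(s_i)-\sum_{c\notin\operatorname{im}s}p_c\phi_i(c)\Big)\\&=\sum_iQ_i(s)\Big((n+1)p_{s_i}\phi_i(s_i)-\sum_{c=1}^np_c\phi_i(c)+\sum_{j\ne i}p_{s_j}\phi_i(s_j)\Big).\end{aligned}$$

By (12),

$$Q_i(s)\,p_{s_i}\phi_i(s_i)=\xi_i\big(Q(s)-Q_i(s)\big),$$

$$Q_i(s)\,p_{s_j}\phi_i(s_j)=\frac{\xi_i\xi_j}{\xi_i-\xi_j}\Big(Q_i(s)-Q_j\big(s\circ(i\,j)\big)\Big).$$

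Also $\sum_sQ_j(s\circ(i\,j))[s,f]=\Psi_j((i\,j)f)$. Exchanging the names $i$ and $j$ in these last terms gives

$$D\Psi=(n+1)\Big(\sum_i\xi_i\Big)\Psi+\sum_i\xi_i\,\Psi_i\big(\mathsf H_if-b_if\big),$$

where $\mathsf H_i$ is the operator on the left of (4) and $b_i$ is the scalar on the right. The last sum vanishes by (4). Since $D=n(\sum_ap_a-R_1(p))$, this proves (a).

**(b)** By Lemma 5 it suffices to find a basis of each $M_\mu$.

With $t_i=1/\xi_i$, we have $\mathsf H_i=-t_i\sum_{j\ne i}(1+(i\,j))/(t_i-t_j)$. Up to scalar factors and shifts these are the classical Gaudin operators [G], so they commute.

Fix an increasing injection $s$ and a standard tableau $\tau$ of shape $\mu$, with Young vector $f_\tau\in S^\mu$. Put $\varepsilon_a=p_{a+1}/p_a$, and look for a solution of (4) with $\xi_i=\gamma_ip_{s_i}$. Then $\mathsf H_i$, $b_i$ and $\phi_i(a)$ are rational functions of $(\gamma,\varepsilon)$. They are regular at $\varepsilon=0$ provided no $\gamma_i$ is $0$ or $1$. At $\varepsilon=0$,

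$$\mathsf H_i=-(i-1)-\sum_{j<i}(j\,i),\qquad b_i=n+2-s_i-\frac1{1-\gamma_i}.$$

So at $\varepsilon=0$ the vector $f_\tau$ solves (4) when

$$\frac1{1-\gamma_i}=N_i:=(n+1-s_i)+\big(i+c_\tau(i)\big).$$

Both brackets are at least $1$. Hence $N_i\ge2$, and the solution $\gamma_i^0=1-1/N_i$ lies in $[\frac12,1)$.

At $\varepsilon=0$ the commuting operators $\mathsf H_i$ have simple joint spectrum on $S^\mu$. So $f_\tau$ extends to a joint eigenvector that is analytic near $(\gamma^0,0)$, with analytic eigenvalues $\rho_i(\gamma,\varepsilon)$. The values $\rho_i(\gamma,0)$ do not depend on $\gamma$. Thus the equations $\rho_i=b_i$ have a diagonal, invertible Jacobian in $\gamma$ at $(\gamma^0,0)$.

The implicit function theorem now gives a solution of (4) for all small $\varepsilon$. If the $\varepsilon_a$ are small and positive, the $\xi_i$ are distinct and avoid $0,p_1,\dots,p_n$.

As $\varepsilon\to0$, the value $\phi_i(a)$ tends to $0$ for $a<s_i$, to $1-N_i\ne0$ for $a=s_i$, and to $1$ for $a>s_i$. Hence $\Psi$ tends to

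$$\prod_i(1-N_i)\,[s,f_\tau]+\Big(\text{a combination of }[s',f_\tau]\text{ with }\textstyle\sum_i s'_i>\sum_i s_i\Big).$$

The $[s,f_\tau]$ with $s$ increasing form a basis of $M_\mu$. By triangularity in $\sum_i s_i$, the limit vectors also form a basis. So do the vectors $\Psi$, for all sufficiently small positive $\varepsilon$.

Consider the set of $p\in\mathbb C^n$ for which solutions of (4) yield a basis of $F$. It is constructible by Chevalley's theorem. It contains a nonempty open subset of $\mathbb R^n$, so it is Zariski dense. A dense constructible set contains the complement of a hypersurface. ∎

## 6. Proof of Theorem 3

### Part (a)

Put $P=\sum_A\alpha_AE_A$. It preserves every summand in Lemma 5. Let $\theta$ be its largest eigenvalue on $F_2$. The constants carry the top eigenvalue $\sum_A\alpha_A$. So it suffices to show that every eigenvalue on $M_\mu$ is at most $\theta$ when $m=|\mu|\ge3$ and $d^\mu>0$.

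The idea is to embed $M_\mu$ in a space of seatings in which the line carries only a two-card function.

**Step 1: subdecks.** For $T\subseteq[n]$, let $F_2(T)\subseteq\mathcal H_0(T)$ be the span of the vectors $\mathrm{sh}_{T\setminus\{a,b\}}(ab-ba)$ for distinct $a,b\in T$.

By (5), a scalar multiple $\iota$ of $\mathrm{sh}_{[n]\setminus T}$ is an isometry from $\mathcal H_0(T)$ into $F$. It maps $F_2(T)$ into $F_2$, and it maps $\operatorname{im}E^T_{A\cap T}$ into $\operatorname{im}E_A$. Hence $\|E^T_{A\cap T}g\|\le\|E_A\iota g\|$. For $g\in F_2(T)$ this gives

$$\sum_A\alpha_A\|E^T_{A\cap T}g\|^2\le\langle P\iota g,\iota g\rangle\le\theta\|g\|^2.\tag{13}$$

**Step 2: adding tables.** Take $r=m-2$. Sorting seatings by the set $T$ of cards in the line gives an orthogonal decomposition

$$\mathcal H_r([n])=\bigoplus_T\mathcal H_0(T)\otimes\mathcal C([n]\setminus T),$$

where $\mathcal C(T')$ is spanned by the arrangements of $T'$ at the $r$ tables.

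Each insertion goes either into the line or to a table. Expanding $\mathrm{sh}_A$ accordingly shows that

$$\operatorname{im}E_A\subseteq\bigoplus_T\operatorname{im}E^T_{A\cap T}\otimes\mathcal C([n]\setminus T).$$

Thus $E_A\le\bigoplus_TE^T_{A\cap T}\otimes1$ as orthogonal projections. By (13),

$$\langle Pv,v\rangle\le\theta\|v\|^2\qquad\text{for all }v\in\mathcal N:=\bigoplus_TF_2(T)\otimes\mathcal C([n]\setminus T).\tag{14}$$

**Step 3: embedding $M_\mu$ in $\mathcal N$.** Consider the vector

$$(12-21)\otimes(3)(4)\cdots(m)\in\mathcal H_r([m]),$$

in which each of $3,\dots,m$ is alone at a table. It is harmonic. Its relabellings span a copy of $\operatorname{Ind}_{\mathfrak S_2}^{\mathfrak S_m}\mathrm{sgn}$.

By Frobenius reciprocity, this module contains $S^\mu$ for every $\mu\ne(m)$. Our $\mu$ qualifies, because $d^{(m)}=0$. So (8) gives a nonzero map $M_\mu\to\mathcal H_r([n])$ commuting with $\mathfrak S_n$ and all $E_A$.

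This map is injective, since $M_\mu$ is irreducible under these operators by Proposition 6. Expanding insertions as in Step 2 shows that its image lies in $\mathcal N$. Hence every eigenvalue of $P$ on $M_\mu$ has an eigenvector in $\mathcal N$. By (14), it is at most $\theta$. ∎

### Part (b)

We compute the eigenvalues on every one-column summand. Note that $d^{(1^m)}=1$ for even $m$.

**Proposition 7.** *Let $m$ be even, with $2\le m\le n$. The eigenvalues of $R_k(p)$ on $M_{(1^m)}$ are*

$$\frac{n+1}{n+1-k}\,e_k(y_j:j\notin J),\qquad J\subseteq[n],\quad|J|=m .$$

*Proof.* By continuity of the characteristic polynomial, we may assume that the weights are distinct. The $y_j$ are then distinct and positive, by Rolle's theorem. Differentiating $y\prod_a(y-p_a)$ gives

$$(n+1-k)\,e_k(p)=(n+1)\,e_k(y).\tag{15}$$

Let $V\in\mathcal V_{(1^m)}(p)$. Put $W=(w_1,\dots,w_m)$ and $g=u^{-h-1}G$. Dividing each basis element of $V$ by $u^{h+1}$ turns (2) into

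$$\operatorname{Wr}(W,g)\ \propto\ u^{-n-1}\prod_a(1+p_au).$$

By (15), the derivative of this function is proportional to $u^{-n-2}\prod_j(1+y_ju)$.

The polynomials $w_1,\dots,w_m,1$ have degrees $m,\dots,1,0$. So $\operatorname{Wr}(W,1)$ is a nonzero constant, and $\operatorname{Wr}(W,1,g)$ is a nonzero constant times $g^{(m+1)}$. By (3),

$$g^{(m+1)}=\pm u^{-n-2}\sum_{k\le h}\frac{(n+1-k)!}{(h-k)!}\,g_ku^k\ \propto\ u^{-n-2}\sum_k(n+1-k)\,r_ku^k .$$

Jacobi's identity

$$\operatorname{Wr}\big(\operatorname{Wr}(W,1),\operatorname{Wr}(W,g)\big)=\operatorname{Wr}(W)\operatorname{Wr}(W,1,g)$$

therefore gives

$$\prod_{j=1}^n(1+y_ju)\ \propto\ \operatorname{Wr}(W)\sum_k(n+1-k)\,r_ku^k .$$

Since $\operatorname{Wr}(W)$ has degree $m$ and $r_0=1$, there is an $m$-element set $J$ with

$$\operatorname{Wr}(W)\propto\prod_{j\in J}(1+y_ju),\qquad\sum_k(n+1-k)\,r_ku^k=(n+1)\prod_{j\notin J}(1+y_ju).$$

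The set $J$ determines $G$, by (3). It also determines the span of $W$, by (KP) applied to the one-dimensional module $S^{(1^m)}$. So $V\mapsto J$ is injective. By Theorem 1 there are $\binom nm$ spaces $V$, so every $J$ occurs exactly once. ∎

Take $m=2$. Since all $y_j$ are positive, the largest eigenvalue comes from $J=\{1,2\}$. Together with part (a), this proves the formula in (b).

If $\sum_a p_a=1$, then $\sum_jy_j=n/(n+1)$ by (15). The second eigenvalue of $R_1(p)$ is therefore $1-(1+\frac1n)(y_1+y_2)$. ∎

**Example.** For $n=3$ and $p=(1,2,3)$, the critical points are $\frac32$ and $\frac{3\pm\sqrt5}2$. The Markov matrix $R_1(p)/6$ has eigenvalues

$$1,\quad\frac{3+\sqrt5}9,\quad\frac13,\quad\frac{3-\sqrt5}9,\quad0,\quad0 .$$

So the rationality in (1) is special to equal weights. In general the eigenvalues are algebraic, and equation (2) determines them.
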